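\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\qedsymbol}{\emph{Q.E.D.}}

\newcommand{\ri}{\mathrm{i}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
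\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\Large\bf Ruijsenaars duality for all reduced root systems\\[1mm]
from double affine Hecke algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Ruijsenaars showed that the real, non-elliptic systems of Calogero type attached to $A_n$ form six dual pairs, in which the action variables of either system are the positions of the other. We prove that all six dualities hold globally for every reduced irreducible root system, including the exceptional ones. The two phase spaces of a pair are identified with the same component of the real spectrum of a Poisson algebra furnished by the double affine Hecke algebra. It follows that the trigonometric systems are toric systems on $\bC^r$ or on weighted projective spaces, and that the repulsive rational and hyperbolic systems have factorized scattering. We also derive the hyperbolic Ruijsenaars--Schneider system of type $A$ by reduction from pairs of positive matrices, as Feh\'er and Ayadi had proposed.
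\end{abstract}

\section{Introduction}

Integrable systems of Calogero type can be attached to any root system. They have rational, hyperbolic and trigonometric versions, each with a relativistic deformation; see \cite{OP,RS,SR-CRM,Cha}. This paper is about the global structure of their real phase spaces.

For the root system $A_n$ this structure was determined by Ruijsenaars \cite{R88,R95}. He found that the action-angle map of each system takes values in the phase space of another system of the same family, and that its inverse is the action-angle map of that second system. This duality gives the range of the conserved quantities, all singular Liouville tori, the frequencies and the scattering.

Much later work sought to explain the duality by reduction, in the spirit of \cite{KKS,FGNR}. Feh\'er and Klim\v c\'\i k did so for three dual pairs \cite{FK1,FK2,FK3}, and Feh\'er and Ayadi \cite{FA} treated the trigonometric Sutherland system with its coverings (see also \cite{LMRS}). Among the problems left open in \cite{FA} are the extension of the duality beyond type $A$, specifically to $BC_n$, and the derivation of the hyperbolic Ruijsenaars--Schneider system by a real reduction. Duality has since been proved for the hyperbolic and trigonometric $BC_n$ Sutherland systems \cite{P1,FG}, for a deformation of the latter \cite{FM}, and for a two-parameter hyperbolic van Diejen system \cite{P3}. These proofs rest on matrix identities peculiar to the classical series. We know of no earlier global duality theorem for an exceptional root system, or for a compact system outside type $A$.

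Over the complex numbers more is known. Etingof and Ginzburg \cite{EG} and Oblomkov \cite{Obl} studied the centres of the double affine Hecke algebras at the classical level. Their spectra are completed complex phase spaces, and Cherednik's duality \cite{Ch,Mac} acts on them; the case $C^\vee C_n$ is worked out in \cite{CR}. This does not settle the real problem. A real form of such a variety may be singular or disconnected, and it may contain points where particles collide. One has to show that the physical phase space of one system corresponds exactly to that of the other.

To describe our result, let $R$ be a reduced irreducible root system of rank $r$ with Weyl group $W$, let $g_\alpha>0$ be $W$-invariant couplings, and let $\mu,\beta\in\{0,1,\ri\}$. Put
\begin{equation}
\sh_\mu(t):=\frac{2}{\mu}\sinh\frac{\mu t}{2},\quad \sh_0(t):=t,\qquad
U_\alpha(q):=\frac{\sh_{\ri\mu\beta}(g_\alpha)^2}{\sh_\mu(\ip{\alpha}{q})^2},\qquad
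F_\alpha:=1+\beta^2U_\alpha .
\label{UF}
\end{equation}
Typical Hamiltonians, for $\beta=0$ and for $\beta\neq0$ respectively, are
\begin{equation}
\frac12|p|^2+\frac12\sum_{\alpha>0}|\alpha|^2U_\alpha(q)
\qquad\hbox{and}\qquad
\sum_{\lambda\in W\varpi}e^{\beta\ip{\lambda}{p}}\prod_{\alpha>0}F_\alpha(q)^{|\ip{\alpha}{\lambda}|/2},
\end{equation}
where $\varpi$ is a minuscule coweight. The full commuting families, which exist also when there is no such coweight, are defined in Section 2. The nine systems and their phase spaces are listed below, with $\fC$ denoting the open Weyl chamber or alcove and RS standing for Ruijsenaars--Schneider.
\begin{center}\small
\begin{tabular}{c|ccc}
 & $\mu=0$ & $\mu=1$ & $\mu=\ri$\\ \hline
$\beta=0$ & rational Calogero & hyperbolic Sutherland & trigonometric Sutherland\\
 & $T^*\fC$ & $T^*\fC$ & $T^*\fC$\\[1mm]
$\beta=1$ & rational RS & hyperbolic RS & trigonometric RS\\
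 & $T^*\fC$ & $T^*\fC$ & $T^*\fC$\\[1mm]
$\beta=\ri$ & completed rational RS & completed hyperbolic RS & compact RS\\
 & $\bC^r$ & $\bC^r$ & weighted projective space
\end{tabular}
\end{center}
Our main result, Theorem \ref{main}, says that \emph{transposition of this table is a global action-angle duality for every $R$}. It holds both for the systems attached to the pair $(R,R^\vee)$ and for the twisted systems attached to $(R,R)$. The couplings need not be equal or generic.

The proof needs no explicit diagonalization of a Lax matrix. The symmetric functions of the positions and the commuting Hamiltonians generate a Poisson algebra, which by Cherednik's theorem is the same for the two systems of a pair. We let the couplings vary and prove that the regular part of each real phase space is connected, open and closed in the set of real points of this algebra at which the bracket has full rank. Two such sets coincide as soon as they meet, and they meet at weak coupling. Closedness comes from a positivity property of one Hamiltonian. Openness comes from a description of the algebra away from the collisions, which also produces the completions in the last row of the table.

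Section 2 introduces the systems and recalls the algebraic duality. Section 3 proves the main theorem. Section 4 applies it to oscillations, scattering and coverings, and Section 5 lists some remaining questions. The appendix, which is independent of the rest, treats the reduction problem of \cite{FA} mentioned above.

\section{The systems and their algebraic duality}

\subsection{Root data and phase spaces}

Let $R$ span the Euclidean space $V$, with simple roots $\alpha_1,\dots,\alpha_r$ and highest root $\theta=\sum_jN_j\alpha_j$. As in \cite{Mac}, we fix a second root system $R'$ with a bijection $\alpha\mapsto\alpha'$. Either $R'=R^\vee$ and $\alpha'=\alpha^\vee=2\alpha/|\alpha|^2$, or $R'=R$ and $\alpha'=\alpha$. In the second case the short roots are normalized to have squared length $2$. (If there is only one root length, all roots count as short.) Let $P,P'$ be the weight lattices, $Q,Q'$ the root lattices and $\omega_j,\omega_j'$ the fundamental weights of $R,R'$. Set
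\begin{equation}
m_\alpha:=\tfrac12\ip{\alpha}{\alpha'},\qquad
n_\alpha(\lambda):=\ip{\alpha'^\vee}{\lambda}=\ip{\alpha}{\lambda}/m_\alpha ,
\end{equation}
so that $n_\alpha(P')=\bZ$.

A \emph{system} is specified by the data $(R,R',\mu,\beta,g)$. Its \emph{dual} has the data $(R',R,\beta,\mu,g)$, with $g_{\alpha'}:=g_\alpha$. Objects that belong to the dual system carry a prime. The couplings range over the open convex set $G$ defined by $g_\alpha>0$ together with
\begin{equation}
g_\alpha<2\pi\quad\hbox{if }\mu=\beta=1,\qquad\quad
h_g:=g_\theta+\sum_{j=1}^rN_jg_{\alpha_j}<2\pi\quad\hbox{if }\mu=\beta=\ri .
\end{equation}
The tables of root systems show that $h_g=\frac1r\sum_{\alpha\in R}g_\alpha$. Hence $G'=G$.

Put $\cJ:=\{1,\dots,r\}$ if $\mu\neq\ri$ and $\cJ:=\{0,\dots,r\}$ if $\mu=\ri$. Let $\alpha_0:=-\theta$, $a_0(q):=2\pi-\ip{\theta}{q}$, and $a_j(q):=\ip{\alpha_j}{q}$ for $j\geq1$. We abbreviate $g_{\alpha_j},m_{\alpha_j},n_{\alpha_j}$ to $g_j,m_j,n_j$ and define
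\begin{equation}
\fC:=\{q\in V\mid a_j(q)>0\ \ \forall j\in\cJ\}.
\end{equation}
For $\beta\neq\ri$ the phase space is $M:=T^*\fC=\{(q,p)\}$, with $\{q_j,p_k\}_M=\delta_{jk}$ in orthonormal coordinates.

For $\beta=\ri$ the positions are confined to the polyhedron
\begin{equation}
\Delta:=\{q\in V\mid I_j(q)\geq0\ \ \forall j\in\cJ\}\subset\fC,\qquad I_j(q):=(a_j(q)-g_j)/m_j .
\end{equation}
If $\mu\neq\ri$ we take $M:=\bC^r$. If $\mu=\ri$ we put $d_0:=1$ and $d_j:=n_\theta(\omega_j')=N_jm_j/m_\theta$, and take the weighted projective space
\begin{equation}
M:=\Bigl\{z\in\bC^{r+1}\Bigm|\sum_{j=0}^rd_j|z_j|^2=\frac{2\pi-h_g}{m_\theta}\Bigr\}\Big/U(1),
\label{WP}
\end{equation}
where $U(1)$ acts with the weights $d_j$. In both cases the symplectic form is induced by $\ri\sum_{j\in\cJ}d\bar z_j\wedge dz_j$, and the position map $q:M\to\Delta$ is defined by $I_j(q)=|z_j|^2$. Where all $z_j\neq0$, the conjugate momentum is the angle $p=\sum_{j\in\cJ}(\arg z_j)\,\alpha_j'^\vee$.

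The space (\ref{WP}) is an orbifold, and its smooth functions are the $U(1)$-invariant smooth functions on the ellipsoid. We call a point \emph{regular} if its isotropy group is trivial. In the other eight cases all points are called regular. A diffeomorphism means a homeomorphism that identifies the algebras of smooth functions. We write $\bM$ for the total space of the family of phase spaces over $G$, and $\bM^\circ$ for its set of regular points. This set is connected and dense in $\bM$.

For $\beta\neq0$ and $\lambda\in P'$, define
\begin{equation}
u_\lambda:=e^{\beta\ip{\lambda}{p}}A_\lambda(q),\qquad A_\lambda:=\prod_{\alpha>0}F_\alpha^{|n_\alpha(\lambda)|/2}.
\label{ureal}
\end{equation}
For $\beta=\ri$ we also put $Z_\lambda:=\prod_{j\in\cJ}z_j^{[n_j(\lambda)]}$, where $z^{[n]}$ means $z^n$ if $n\geq0$ and $\bar z^{|n|}$ if $n<0$. When $\mu=\ri$, the map $\lambda\mapsto(n_j(\lambda))_{j\in\cJ}$ identifies $P'$ with $\{n\in\bZ^{r+1}\mid\sum_jd_jn_j=0\}$. Thus the $Z_\lambda$ and the $|z_j|^2$ generate all polynomials in $z,\bar z$ if $\mu\neq\ri$, and all $U(1)$-invariant ones if $\mu=\ri$.

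\begin{lemma}\label{factor}
Let $\beta=\ri$. Then $F_\alpha=\tilde F_\alpha\prod_{j\in\cJ:\,\alpha_j=\pm\alpha}I_j$, where $\tilde F_\alpha$ is analytic and positive near $\{(g,q)\mid g\in G,\ q\in\Delta\}$. Consequently $u_\lambda$ extends smoothly to $M$, as
\begin{equation}
u_\lambda=Z_\lambda\tilde A_\lambda(q),\qquad \tilde A_\lambda:=\prod_{\alpha>0}\tilde F_\alpha^{|n_\alpha(\lambda)|/2}.
\label{uZ}
\end{equation}
\end{lemma}

\begin{proof}
For $\alpha>0$ and $a=\ip{\alpha}{q}$ we have $F_\alpha=\sh_\mu(a-g_\alpha)\sh_\mu(a+g_\alpha)/\sh_\mu(a)^2$. If $\mu=\ri$, the second factor equals $\sh_\ri(2\pi-a-g_\alpha)$. A positive root, finite or affine, is a non-negative integer combination of the $a_j$, and it is conjugate to one of the $a_j$ that occur in it. Hence $a\geq g_\alpha$ on $\Delta$, strictly unless $\alpha$ is simple. Likewise $2\pi-a\geq g_\alpha$ for $\mu=\ri$, strictly unless $\alpha=\theta$.
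\end{proof}

\subsection{Dunkl--Cherednik operators}

We now pass to complex variables $x,y\in V_\bC$ and treat the couplings as indeterminates, one for each $W$-orbit of roots. If $\mu\beta\neq0$, let $\bk:=\bC[\tau_\alpha^{\pm1}]$ and $\delta_\alpha:=\tau_\alpha-\tau_\alpha^{-1}$. If $\mu\beta=0$, let $\bk:=\bC[\delta_\alpha]$ and $\tau_\alpha:=1$. The substitution $\delta\to-\delta$ will mean $\tau\to\tau^{-1}$ in the first case.

Let $\cP$ be the algebra of polynomials in $x$ if $\mu=0$, and the span of the $e^{\ip{\lambda}{x}}$, $\lambda\in P$, if $\mu\neq0$. We regard the analogous algebra $\cP'$, built from $\beta$ and $P'$, as consisting of functions of $y$. Put
\begin{equation}
D_\alpha:=\begin{cases}\ip{\alpha}{x},&\mu=0,\\ 1-e^{-\ip{\alpha}{x}},&\mu\neq0,\end{cases}
\qquad D:=\prod_{\alpha\in R}D_\alpha,\qquad b_\alpha:=\frac{\delta_\alpha}{D_\alpha},
\end{equation}
\begin{equation}
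\cO:=\bk\otimes\cP[D^{-1}],\qquad \cC:=\cO\otimes\cP',\qquad \cD:=\cC\rtimes W .
\end{equation}
The algebra $\cC$ carries the $\bk$-linear Poisson bracket with $\{x_j,y_k\}=\delta_{jk}$.

If $\beta=0$, the classical Dunkl operators are
\begin{equation}
Y_\xi:=\ip{\xi}{y}+\sum_{\alpha>0}n_\alpha(\xi)\,b_{-\alpha}\,s_\alpha\in\cD,\qquad\xi\in V .
\label{Dunkl}
\end{equation}
If $\beta\neq0$, then $\cD$ contains the extended affine Weyl group $\widehat W=W\ltimes P'$, with translations $t_\lambda=e^{\ip{\lambda}{y}}$. Let $\varphi\in R$ be the root for which $\varphi'$ is the dominant short root of $R'$. The group $\widehat W$ is generated by the simple reflections $s_0=t_{\varphi'}s_\varphi,s_1,\dots,s_r$ and the group $\Pi$ of elements of length zero. Set $\gamma_0:=-\varphi$, $\gamma_j:=\alpha_j$ for $j\geq1$, and
\begin{equation}
c_\alpha:=\tau_\alpha-b_\alpha,\qquad T_j:=b_{\gamma_j}+c_{\gamma_j}s_j,\qquad j=0,\dots,r.
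\label{DL}
\end{equation}
For a reduced word $w=\pi s_{j_1}\cdots s_{j_\ell}$ put $T_w:=\pi T_{j_1}\cdots T_{j_\ell}$. The Cherednik operators are given by $Y^\lambda:=T_{t_\lambda}$ for dominant $\lambda\in P'$ and by $Y^{\lambda-\nu}:=Y^\lambda(Y^\nu)^{-1}$.

The quantum operators result from replacing $y$ by $\hbar\,\partial/\partial x$ and, in the coefficients of $T_0$, $\ip{\varphi}{x}$ by $\ip{\varphi}{x}+\hbar$. Let $\bk_\hbar:=\bk[\hbar]$ if $\mu\beta=0$. Otherwise let $\bk_\hbar:=\bk[e^{\pm\hbar/N}]$, where $N$ is a positive integer with $N\ip{P}{P'}\subset\bZ$. Denote by $\bH$ the $\bk_\hbar$-algebra generated by $\cP$, $W$ and the quantum $Y_\xi$ if $\beta=0$, and by $\cP$, $\Pi$ and the quantum $T_j$ if $\beta\neq0$. This is the double affine Hecke algebra, or one of its degenerations, in its faithful basic representation. We use the following known facts.

\begin{theorem}[Dunkl, Cherednik]\label{DAHA}
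\emph{(i)} The quantum operators $Y$ are well defined and commute. They give a homomorphism $\cP'\to\bH$, $f\mapsto f(Y)$.

\emph{(ii)} As a left $\bk_\hbar\otimes\cP$-module, $\bH$ is spanned by the $T_w$, $w\in\widehat W$, if $\beta\neq0$, and by the products of monomials in the $Y_\xi$ with elements of $W$ if $\beta=0$.

\emph{(iii)} There is a $\bk_\hbar$-linear anti-isomorphism $\bH'\to\bH$ that sends $f(x')$ to $f(Y)$ for $f\in\cP'$, and $f(Y')$ to $f(x)$ for $f\in\cP$.
\end{theorem}

For $\mu\beta\neq0$ see \cite[Chapter 3]{Ch} and \cite[Sections 3.5, 4.3, 4.7]{Mac}; the symbols $X^\lambda$ and $q$ of \cite{Mac} are our $e^{-\ip{\lambda}{x}}$ and $e^\hbar$. When just one of $\mu,\beta$ vanishes, (iii) compares the differential and the difference representations of the degenerate algebra \cite{Ch97,Op}. For $\mu=\beta=0$ see \cite[Section 4]{EG}. The operators (\ref{Dunkl}) differ from the customary ones by a sign, the substitution $x\to-x$, and conjugation with the usual weight function.

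Recall that $\cC^W$ is central in $\cD$. The next statement is the complex duality \cite{EG,Obl} in the form that we need.

\begin{proposition}\label{complex}
For $f\in\cP'^{\,W}$, the classical operator $H_f:=f(Y)$ belongs to $\cC^W$. Let $\cA\subset\cC^W$ be the Poisson algebra generated by $\bk$, $\cP^W$ and all $H_f$. There is a $\bk$-algebra isomorphism $\Theta:\cA'\to\cA$ that reverses the bracket and satisfies
\begin{equation}
\Theta(f(x'))=H_f\quad(f\in\cP'^{\,W}),\qquad \Theta(H'_f)=f(x)\quad(f\in\cP^W).
\label{Theta}
\end{equation}
In particular, the $H_f$ are in involution.
\end{proposition}

\begin{proof}
Let $h$ stand for $\hbar$ if $\mu\beta=0$ and for $N(e^{\hbar/N}-1)$ otherwise, and let $\sigma:\bH\to\cD$ be the classical limit. The images of the elements in (ii) are linearly independent over $\bk\otimes\cP$, by triangularity with respect to the length or to the degree in $y$. Hence $\ker\sigma=h\bH$.

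Put $\mathbf Z:=\{a\in\bH\mid[a,\bH]\subset h\bH\}$. An element of $\cD$ that commutes with $\cP$ lies in $\cC$. If it also commutes with $T_j$ (or $s_j$) for $j=1,\dots,r$, then it is $W$-invariant. Thus $\mathbf Z=\sigma^{-1}(\cC^W)$. For $a,b\in\mathbf Z$ we have $\sigma((ba-ab)/h)=\{\sigma(a),\sigma(b)\}$. Indeed, the terms of order $\hbar$ in $a$ and $b$ do not contribute, because $\sigma(a)$ and $\sigma(b)$ are central in $\cD$. The anti-isomorphism in (iii) maps $\mathbf Z'$ onto $\mathbf Z$, so it induces a bracket-reversing isomorphism $\sigma'(\mathbf Z')\to\sigma(\mathbf Z)$. All assertions follow, since $\cP^W\subset\mathbf Z$ and $\cP'^{\,W}\subset\mathbf Z'$.
\end{proof}

\section{The real systems in duality}

We first describe $\cA$ away from the collision locus $D=0$ and realize it by functions on $\bM$. Then we locate $\bM$ among the real points of $\cA$. The duality is deduced in the last subsection.

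\subsection{The Poisson algebra away from the collisions}

If $\beta=0$, put $\cB:=\cC$. If $\beta\neq0$, put
\begin{equation}
F_\alpha:=c_\alpha c_{-\alpha}=1+b_\alpha b_{-\alpha},\qquad
C_\lambda:=\prod_{\alpha\in R:\ n_\alpha(\lambda)>0}c_{-\alpha}^{\,n_\alpha(\lambda)},\qquad
u_\lambda:=C_\lambda e^{\ip{\lambda}{y}},
\label{ualg}
\end{equation}
and $\cB:=\bigoplus_{\lambda\in P'}\cO u_\lambda$. Lemma \ref{real} will justify the reuse of the symbols $F_\alpha$ and $u_\lambda$. We have $w(u_\lambda)=u_{w\lambda}$ and
\begin{equation}
u_\lambda u_\nu=u_{\lambda+\nu}\prod_{\alpha>0}F_\alpha^{\,e_\alpha(\lambda,\nu)},\qquad
e_\alpha(\lambda,\nu):=\tfrac12\bigl(|n_\alpha(\lambda)|+|n_\alpha(\nu)|-|n_\alpha(\lambda+\nu)|\bigr).
\label{mult}
\end{equation}
These relations are familiar from abelian Coulomb branches \cite{BFN}. In
\[
\{u_\lambda,u_\nu\}=(\partial_\nu\log C_\lambda-\partial_\lambda\log C_\nu)\,u_\lambda u_\nu
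\]
the roots $\pm\alpha$ contribute only if $n_\alpha(\lambda)n_\alpha(\nu)<0$. They then contribute a constant multiple of $\partial_\alpha\log F_\alpha$, while $e_\alpha(\lambda,\nu)\geq1$. Hence $\cB$ is a $W$-stable Poisson subalgebra of $\cC$.

For $\beta\neq0$ we write $f_\lambda:=\sum_{\nu\in W\lambda}e^{\ip{\nu}{y}}$ and $H_\lambda:=H_{f_\lambda}$. Let $\lambda_+$ be the dominant element of $W\lambda$, and let $\leq$ denote the dominance order of $R'$.

\begin{lemma}\label{structure}
If $\beta=0$, every $H_f$ is even in $x$ and even in $\delta$. If $\beta\neq0$, then
\begin{equation}
H_\lambda=\sum_{\nu:\ \nu_+\leq\lambda_+}a_{\lambda\nu}u_\nu,\qquad a_{\lambda\nu}\in\cO,\qquad a_{\lambda\nu}=1\ \hbox{ for }\nu\in W\lambda .
\label{tri}
\end{equation}
The $a_{\lambda\nu}$ are even in $x$ and even in $\delta$, and $a_{-\lambda,-\nu}=a_{\lambda\nu}$. Moreover, $\sum_\nu a_{\lambda\nu}C_\nu\in\bk$.
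\end{lemma}

\begin{proof}
Let $\beta=0$. The automorphism $w\mapsto\det(w)w$ and the anti-automorphism $w\mapsto w^{-1}$ of $\cD$, both equal to the identity on $\cC$, fix $H_f$. They act on (\ref{Dunkl}) as the substitutions $\delta\to-\delta$ and $x\to-x$. This proves the first claim.

Let $\beta\neq0$, and consider the intertwiners $\Phi_j:=c_{\gamma_j}s_j$. For a reduced word $w=\pi s_{j_1}\cdots s_{j_\ell}$, the product $\Phi_w:=\pi\Phi_{j_1}\cdots\Phi_{j_\ell}$ equals $(\prod c_\gamma)\,w$, where $\gamma$ runs over the gradients of the positive affine roots of $\widehat W$ made negative by $w^{-1}$. So $\Phi_w$ does not depend on the word, and $\Phi_{t_\lambda}=u_\lambda$. Since $\Phi_j^2=F_{\gamma_j}$, the space $\cE:=\bigoplus_w\cO\Phi_w$ is an algebra, and $\cE\cap\cC=\cB$. It contains
\begin{equation}
T_j=\Phi_j+b_{\gamma_j},\qquad T_j^{-1}=\Phi_j-b_{-\gamma_j}.
\label{TPhi}
\end{equation}
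Along a reduced word of $t_\nu$ one has $Y^\nu=\pi T_{j_1}^{\pm1}\cdots T_{j_\ell}^{\pm1}$ with suitable signs \cite[Section 3.2]{Mac}. Hence $Y^\nu-u_\nu$ is a combination of the $\Phi_w$ with $w<t_\nu$ in the Bruhat order. As $t_\kappa<t_\nu$ implies $\kappa_+<\nu_+$, and as $H_\lambda\in\cC$, we obtain (\ref{tri}).

The algebra $\cE$ has a presentation with generators $\cO$, $\Pi$ and the $\Phi_j$. The relations are the braid relations, $\Phi_j^2=F_{\gamma_j}$, $\Phi_ja=s_{\gamma_j}(a)\Phi_j$ for $a\in\cO$, and those expressing the action of $\Pi$. Since $F_\alpha$ is even in $x$ and in $\delta$, the following three maps are well defined; their effect on $T_w$ is read off from (\ref{TPhi}).
\begin{center}
\begin{tabular}{llll}
automorphism: & $\delta\to-\delta$ on $\cO$, & $\Phi_w\mapsto(-1)^{\ell(w)}\Phi_w$, & $T_w\mapsto(-1)^{\ell(w)}T_w$;\\
automorphism: & $x\to-x$ on $\cO$, & $\Phi_w\mapsto(-1)^{\ell(w)}\Phi_w$, & $T_w\mapsto(-1)^{\ell(w)}(T_{w^{-1}})^{-1}$;\\
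anti-automorphism: & identity on $\cO$, & $\Phi_w\mapsto\Phi_{w^{-1}}$, & $T_w\mapsto T_{w^{-1}}$.
\end{tabular}
\end{center}
Let $w_0$ be the longest element of $W$. For dominant $\lambda$ the lengths add up on both sides of $t_{-\lambda}w_0=w_0t_{-w_0\lambda}$, whence $T_{t_{-\lambda}}=T_{w_0}Y^{-w_0\lambda}T_{w_0}^{-1}$. The sign $\epsilon_\lambda:=(-1)^{\ell(t_\lambda)}$ is a character of $P'/Q'$. Therefore the three maps send $Y^\lambda$, for any $\lambda$, to
\[
\epsilon_\lambda Y^\lambda,\qquad \epsilon_\lambda T_{w_0}Y^{w_0\lambda}T_{w_0}^{-1},\qquad T_{w_0}Y^{-w_0\lambda}T_{w_0}^{-1}.
\]
They send the central element $H_\lambda$ to $\epsilon_\lambda H_\lambda$, $\epsilon_\lambda H_\lambda$ and $H_{-\lambda}$. Since $\epsilon_\nu=\epsilon_\lambda$ for all $\nu$ in (\ref{tri}), comparison of coefficients gives the three symmetries.

Finally, let $\cD$ act on $\cO$ with the translations acting trivially. Then $T_j\cdot1=\tau_{\gamma_j}$ and $\pi\cdot1=1$. Thus $\sum_\nu a_{\lambda\nu}C_\nu=H_\lambda\cdot1\in\bk$.
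\end{proof}

\begin{lemma}\label{local}
We have $\cB=\cO\cdot\cA$ and $\cB^W=\cA[D^{-1}]$.
\end{lemma}

\begin{proof}
By Lemma \ref{structure}, $\cO\cdot\cA$ is a subalgebra of $\cB$. It is stable under the $\cO$-linear derivations $\{f,\cdot\}=\sum_j(\partial f/\partial x_j)\,\partial/\partial y_j$, $f\in\cP^W$. The Jacobian of the $r$ basic invariants is a non-zero multiple of the Weyl denominator, which is a unit of $\cO$. So $\cO\cdot\cA$ is stable under each $\partial/\partial y_j$.

If $\beta\neq0$, it follows that $\cO\cdot\cA$ contains each term of (\ref{tri}) separately, and hence every $u_\lambda$. If $\beta=0$, take $f=\frac12\ip{y}{y}$. The coefficient of the unit element of $W$ in $f(Y)$ is
\begin{equation}
H_f=\frac12\ip{y}{y}+\frac12\sum_{\alpha>0}|\alpha'^\vee|^2b_\alpha b_{-\alpha},
\label{H2}
\end{equation}
so $\cO\cdot\cA$ contains every $y_j$. This proves the first equality. Averaging over $W$ gives the second.
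\end{proof}

We now impose the reality conditions. Let $\varepsilon:=\ri$ if $\mu=\ri$ and $\varepsilon:=1$ otherwise, and define $\varepsilon'$ from $\beta$ in the same way. We turn the elements of $\cB$ into functions on $\bM$ by the substitutions
\begin{equation}
x=\varepsilon q,\qquad \tau_\alpha=e^{\ri\mu\beta g_\alpha/2}\ \ (\mu\beta\neq0),\qquad
\delta_\alpha=\ri\varepsilon\varepsilon'g_\alpha\ \ (\mu\beta=0),
\label{subst}
\end{equation}
together with $y=p$ if $\beta=0$, and with (\ref{ureal}) for $u_\lambda$ if $\beta\neq0$. From now on the elements of $\cP$ and $\cP'$ are viewed as functions on $V$, by evaluating them at $\varepsilon v$ and $\varepsilon'v$ for $v\in V$. Let $\cS\subset\cP^W$ and $\cS'\subset\cP'^{\,W}$ consist of the real-valued ones. The algebra $\cS$ separates the points of $\fC$ and provides coordinates on it.

\begin{lemma}\label{real}
These substitutions embed $\cB$ as an algebra of functions on $\bM$ that is closed under complex conjugation, and $\{a,b\}_M=\varepsilon\varepsilon'\{a,b\}$. The function $H_f$ is real for $f\in\cS'$. The subalgebra $\cA$ is closed under conjugation, and $\Theta$ commutes with conjugation.
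\end{lemma}

\begin{proof}
Under (\ref{subst}), $b_\alpha b_{-\alpha}$ becomes $\varepsilon'^2U_\alpha$. So the two meanings of $F_\alpha$ agree, and the functions (\ref{ureal}) obey (\ref{mult}). The resulting homomorphism is injective, because the values of $(\delta,x)$ or $(\tau,x)$ are Zariski dense and the functions $e^{\beta\ip{\lambda}{p}}$, or the monomials in $p$, are linearly independent. For $\beta\neq0$ and where no $F_\alpha$ vanishes, it is given locally by
\[
\varepsilon'p=y+\frac12\sum_{\alpha>0}\alpha'^\vee\log\frac{c_{-\alpha}}{c_\alpha}.
\]
The shift is a gradient in $x$, which proves the formula for the bracket.

Complex conjugation acts by $x\to\pm x$ and $\delta\to\pm\delta$. It fixes $y$ if $\beta=0$, fixes $u_\lambda$ if $\beta=1$, and sends $u_\lambda$ to $u_{-\lambda}$ if $\beta=\ri$. The formulae (\ref{Dunkl}) and (\ref{DL}) have real coefficients. Hence Lemma \ref{structure} shows that $H_f$ is real for $f\in\cS'$.

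Let $\cA_\bR$ be the real algebra generated, by products and the bracket $\{\ ,\ \}_M$, from $\cS$, these $H_f$ and the real-valued elements of $\bk$. It consists of real functions and spans $\cA$, so $\cA=\cA_\bR\oplus\ri\cA_\bR$. The substitutions for the couplings and the factor $\varepsilon\varepsilon'$ are the same for the dual system. Thus (\ref{Theta}) gives $\Theta(\cA'_\bR)=\cA_\bR$.
\end{proof}

\begin{definition}
The system $(R,R',\mu,\beta,g)$ is the phase space $M$ with its position map $q$ and the commuting real Hamiltonians $H_f$, $f\in\cS'$.
\end{definition}

One Hamiltonian will be needed explicitly. Let $\varpi$ be a minuscule weight of $R'$ if there is one. In the remaining types $E_8$, $F_4$, $G_2$ let $\varpi:=\varphi'$. No dominant weight other than $0$ lies below $\varpi$, so for $\beta\neq0$ Lemma \ref{structure} gives the classical limit of Macdonald's operator,
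\begin{equation}
H_{\pm\varpi}=\sum_{\lambda\in W\varpi}(u_{\pm\lambda}-C_{\pm\lambda})+\hbox{const},
\label{Hmac}
\end{equation}
with a constant in $\bk$. We also note that
\begin{equation}
\hbox{for every }\alpha\in R\hbox{ there is }\lambda\in W\varpi\hbox{ with }n_\alpha(\lambda)=1 .
\label{odd}
\end{equation}
For minuscule $\varpi$ this holds because $W\varpi$ spans $V$. In the other three types the short roots of $R'$ form an irreducible system of rank $r\geq2$. Hence one of them is neither orthogonal nor proportional to $\alpha'$, and it has $n_\alpha=\pm1$.

\subsection{The phase space as a real component}

A \emph{real character} of $\cA$ or $\cB$ is a unital algebra homomorphism to $\bC$ that commutes with conjugation. Let $\cX$ and $\cY$ be the sets of real characters of $\cA$ and $\cB$, with the topology of pointwise convergence. They are metrizable, since the algebras have countable dimension. Let $\cX_G\subset\cX$ be the open set on which the values of the couplings come from some $g\in G$. Let $\cY^+\subset\cY$ be the open set on which the values of the couplings and of $\cP$ come from some $(g,q)\in G\times\fC$. The pair $(g,q)$ is then unique.

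\begin{lemma}\label{cover}
The restriction map $\cY\to\cX$ is a local homeomorphism, and it is injective on $\cY^+$.
\end{lemma}

\begin{proof}
The stabilizer of a point of $V_\bC$ in $W$, or in $W\ltimes2\pi\ri Q^\vee$, is generated by reflections; here $Q^\vee$ is the coroot lattice of $R$. So $W$ acts freely on the complex characters of $\cO$, and hence on those of $\cB$. The latter therefore form a $W$-covering of the complex characters of $\cB^W$. By Lemma \ref{local}, the base is the open set $D\neq0$ of complex characters of $\cA$. The covering commutes with conjugation. By uniqueness of local lifts, it restricts to a local homeomorphism between the fixed point sets. Two elements of $\cY^+$ with the same image differ by some $w\in W$, and $w=1$ because both have their position in $\fC$.
\end{proof}

\begin{lemma}\label{chars}
Evaluation maps $\bM$ injectively into $\cY^+$. The image is all of $\cY^+$ if $\beta=0$. It is defined by $\chi(u_\lambda)>0$ for all $\lambda$ if $\beta=1$, and by $q\in\Delta$ if $\beta=\ri$. The image is a neighbourhood of each point of $\bM^\circ$.
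\end{lemma}

\begin{proof}
The case $\beta=0$ is clear. If $\beta=1$, then $F_\alpha\geq1$. By (\ref{mult}), the real characters over $(g,q)$ correspond to the homomorphisms $P'\to\bR^\times$, $\lambda\mapsto\chi(u_\lambda)/A_\lambda(q)$. The positive ones are the $e^{\ip{\lambda}{p}}$. Positivity is an open condition, as it can be tested on a basis of $P'$.

Let $\beta=\ri$. Evaluation is injective because the $Z_\lambda$ and the $|z_j|^2$ separate the points of $M$. Take $\chi\in\cY^+$ with $(g,q)$ in the neighbourhood of Lemma \ref{factor}, and put $v_\lambda:=\chi(u_\lambda)/\tilde A_\lambda(q)$. Then
\begin{equation}
v_{-\lambda}=\bar v_\lambda,\qquad
v_\lambda v_\nu=v_{\lambda+\nu}\prod_{j\in\cJ}I_j^{\,e_{\alpha_j}(\lambda,\nu)},\qquad
|v_\lambda|^2=\prod_{j\in\cJ}I_j^{\,|n_j(\lambda)|}.
\label{v}
\end{equation}
Suppose that $q\in\Delta$. Then $v_\lambda\neq0$ exactly on the sublattice where $n_j(\lambda)=0$ for all $j$ with $I_j(q)=0$. On this sublattice $v_\lambda/|v_\lambda|$ is a unitary character, and we extend it to a unitary character $\psi$ of $P'$. The point with $z_j=\psi(\omega_j')\sqrt{I_j}$ for $j\geq1$, and with $z_0=\sqrt{I_0}$ if $\mu=\ri$, satisfies $Z_\lambda=v_\lambda$ for all $\lambda$. So $\chi$ is a point of $\bM$.

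It remains to show that $q\in\Delta$ whenever $\chi$ is close to a regular point $z$. Let $J:=\{j\mid z_j=0\}$. The map $P'\to\bZ^J$, $\lambda\mapsto(n_j(\lambda))_{j\in J}$, is onto. This is obvious if $\mu\neq\ri$. If $\mu=\ri$, it holds because regularity means $\gcd(d_j\mid j\notin J)=1$. Near $z$ we have $I_k>0$ for $k\notin J$. Given $j\in J$, choose $\lambda$ with $n_k(\lambda)=\delta_{jk}$ for all $k\in J$. The last relation in (\ref{v}) then gives $I_j\geq0$.
\end{proof}

Regularity cannot be dropped here. Already for $\bC^2/\{\pm1\}$, the real points of the algebra of invariants form two cones with a common vertex.

The next lemma excludes collisions.

\begin{lemma}\label{proper}
The evaluation map $\ev:\bM\to\cX_G$ is proper.
\end{lemma}

\begin{proof}
Take a sequence in $\bM$ whose image converges in $\cX_G$. We must find a convergent subsequence. The couplings converge in $G$, and every element of $\cA$ is bounded along the sequence. The elements of $\cS$ show that $q$ is bounded, so we may assume that $q\to q_\infty$. If $\beta=\ri$, the $|z_j|^2=I_j(q)$ are bounded and we are done. If $\beta=0$, then by (\ref{H2}) the function
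\begin{equation}
K:=\frac12|p|^2+\frac12\sum_{\alpha>0}|\alpha'^\vee|^2U_\alpha(q)
\label{K0}
\end{equation}
is bounded. So $p$ is bounded and $q_\infty\in\fC$.

Let $\beta=1$. With $a=\ip{\gamma}{q}$, the function $c_{-\gamma}$ equals
\begin{equation}
1+\frac{\ri g_\gamma}{a},\qquad
\cos\frac{g_\gamma}{2}+\ri\sin\frac{g_\gamma}{2}\coth\frac a2,\qquad
\cosh\frac{g_\gamma}{2}+\ri\sinh\frac{g_\gamma}{2}\cot\frac a2
\label{cexp}
\end{equation}
for $\mu=0,1,\ri$ respectively. Thus $c_\gamma=\overline{c_{-\gamma}}$. We can therefore write $C_\lambda=A_\lambda\zeta_\lambda$ with $|\zeta_\lambda|=1$, and $C_{-\lambda}=\overline{C_\lambda}$. By (\ref{Hmac}), $H_\varpi+H_{-\varpi}$ differs by an element of $\bk$ from
\begin{equation}
K:=2\sum_{\lambda\in W\varpi}A_\lambda(q)\bigl(\cosh\ip{\lambda}{p}-\re\zeta_\lambda(q)\bigr).
\label{K1}
\end{equation}
All terms are non-negative, so each is bounded. As $A_\lambda\geq1$, it follows that $p$ is bounded.

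Suppose that $a_j(q_\infty)=0$ for some $j\in\cJ$, and put $\alpha:=\alpha_j$. We claim that the limits $\eta_\gamma:=\lim c_{-\gamma}/|c_{-\gamma}|$ exist and satisfy
\begin{equation}
\eta_{\pm\alpha}=\pm\ri,\qquad \eta_{s_\alpha\gamma}=\eta_\gamma\quad\hbox{for }\gamma\neq\pm\alpha .
\label{eta}
\end{equation}
If $c_{-\gamma}$ is finite at $q_\infty$, this holds because the reflection in the wall $a_j=0$ fixes $q_\infty$. Otherwise $\ip{\gamma}{q-q_\infty}$ is a root, affine if $\mu=\ri$, and it has a constant sign on $\fC$. By (\ref{cexp}), $\eta_\gamma$ is $\ri$ times this sign. The reflection in the wall $a_j=0$ permutes the positive roots other than $a_j$, and (\ref{eta}) follows.

Choose $\lambda$ as in (\ref{odd}). By (\ref{ualg}) and (\ref{eta}),
\[
\lim\zeta_{s_\alpha\lambda}=\prod_{\gamma:\ n_\gamma(\lambda)>0}\eta_{s_\alpha\gamma}^{\,n_\gamma(\lambda)}=-\lim\zeta_\lambda .
\]
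So one of these two limits has non-positive real part. On the other hand, both $A_\lambda$ and $A_{s_\alpha\lambda}$ are at least $F_\alpha^{1/2}$, which tends to infinity. One term of (\ref{K1}) is then unbounded, a contradiction. Hence $q_\infty\in\fC$.
\end{proof}

Let $\cX^\circ$ be the set of those $\chi\in\cX_G$ for which the skew form $(a,b)\mapsto\chi(\{a,b\})$ on $\cA$ has rank at least $2r$. This definition does not distinguish between positions and Hamiltonians.

\begin{proposition}\label{component}
\emph{(a)} Locally, every smooth function on $M$ is a smooth function of finitely many elements of $\cA_\bR$.

\emph{(b)} The map $\ev:\bM\to\cX_G$ is a closed embedding. The set $\ev(\bM^\circ)$ is a connected component of $\cX^\circ$, and its closure in $\cX_G$ is $\ev(\bM)$.
\end{proposition}

\begin{proof}
The position $q$ is a smooth function of finitely many elements of $\cS$. Since $\cB=\cO\cdot\cA$, every element of $\cB$ has the property stated in (a). For $\beta\neq\ri$ this gives it for $p$. For $\beta=\ri$ it gives it for the $|z_j|^2$ and the $Z_\lambda$, by (\ref{uZ}). This proves (a); in the case (\ref{WP}) we use Schwarz's theorem \cite{Sch} that the smooth invariants of a compact linear group are smooth functions of generating polynomial invariants.

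The map $\ev$ is injective by Lemmas \ref{cover} and \ref{chars}, and proper by Lemma \ref{proper}. So it is a closed embedding. At a regular point the differentials of $\cA_\bR$ span the cotangent space by (a), and the rank is $2r$. At any other point the Hamiltonian vectors, taken in an orbifold chart, are fixed by the isotropy group. This group acts non-trivially, so the rank is smaller. Hence $\ev(\bM^\circ)=\ev(\bM)\cap\cX^\circ$, which is closed in $\cX^\circ$. It is open by Lemmas \ref{cover} and \ref{chars}. Since $\bM^\circ$ is connected and dense in $\bM$, (b) follows.
\end{proof}

\subsection{The duality map}

\begin{theorem}\label{main}
Let $R$ be a reduced irreducible root system, $R'\in\{R^\vee,R\}$, $\mu,\beta\in\{0,1,\ri\}$ and $g\in G$. Let $M$ and $M'$ be the phase spaces of the systems $(R,R',\mu,\beta,g)$ and $(R',R,\beta,\mu,g)$. There is a unique anti-symplectic diffeomorphism $\cR:M\to M'$ such that
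\begin{equation}
H_f=f\circ q'\circ\cR\quad\forall f\in\cS',\qquad\qquad f\circ q=H'_f\circ\cR\quad\forall f\in\cS .
\label{duality}
\end{equation}
It preserves the regular points and is real-analytic on them. Its inverse is the corresponding map $\cR'$ of the dual system.
\end{theorem}

\begin{proof}
By Proposition \ref{complex} and Lemma \ref{real}, $\Theta^*(\chi):=\chi\circ\Theta$ defines a homeomorphism $\cX\to\cX'$. It preserves the couplings and maps $\cX^\circ$ onto $\cX'^\circ$. By Proposition \ref{component}, both $\Theta^*\ev(\bM^\circ)$ and $\ev'(\bM'^\circ)$ are connected components of $\cX'^\circ$. We show that they meet.

At $g=0$ we have $b_\alpha=0$ and $c_\alpha=1$. So $T_j=s_j$ and $H_f=f(y)$, and the same holds in the dual system. Consider the two maps on $\cA'$ given by
\[
a\mapsto\Theta(a)|_{g=0}\qquad\hbox{and}\qquad a\mapsto a|_{g=0,\ x'=y,\ y'=x}.
\]
Both are bracket-reversing homomorphisms, and they agree on the generators. Hence they are equal.

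Fix $v\in\fC$ and $v'\in\fC'$. Let $\chi_0\in\cY$ be evaluation at $g=0$, $(q,p)=(v,v')$, and let $\chi_0'\in\cY'$ be evaluation at $g=0$, $(q',p')=(v',v)$. We have just seen that $\Theta^*(\chi_0|_\cA)=\chi_0'|_{\cA'}$. For small $g\in G$ the coordinates $(v,v')$ define a point $m_g\in\bM^\circ$, and $\ev(m_g)\to\chi_0|_\cA$ as $g\to0$. By Lemma \ref{cover}, the characters $\Theta^*\ev(m_g)$ lift to real characters $\chi_g'\in\cY'$ that tend to $\chi_0'$. For small $g$ they lie in $\cY'^+$. They are positive on the $u'_\lambda$ if $\mu=1$, and their position is interior to $\Delta'$ if $\mu=\ri$. By Lemma \ref{chars} they are points of $\bM'^\circ$.

The two components therefore coincide, and so do their closures in $\cX'_G$. We obtain a homeomorphism
\begin{equation}
\cR:=(\ev')^{-1}\circ\Theta^*\circ\ev:\ \bM\to\bM'
\end{equation}
that preserves $g$ and the regular points, with $a\circ\cR=\Theta(a)$ for all $a\in\cA'$. This includes (\ref{duality}). By Proposition \ref{component}(a), $\cR$ is a diffeomorphism for each $g$, and it reverses the Poisson bracket because $\Theta$ does. Near a regular point, $2r$ suitable elements of $\cA'_\bR$ and their images under $\Theta$ are analytic coordinates on $M'$ and $M$. Hence $\cR$ is analytic there.

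Any anti-symplectic diffeomorphism satisfying (\ref{duality}) pulls back $\cA'$ according to $\Theta$, and $\cA'$ separates the points of $M'$. This proves uniqueness, and uniqueness gives $\cR^{-1}=\cR'$.
\end{proof}

Composing $\cR$ with the time reversal $p'\to-p'$, or $z'\to\bar z'$, gives a symplectomorphism, which is the convention of \cite{R88,R95,FA}. If $R'=R$ and $\mu=\beta$, then $\cR$ is an involution of $M$ and the system is self-dual. For $R=R'=C_n$ and $\mu=\beta=1$ this is the self-duality proved in \cite{P3}.

\section{Oscillations, scattering and coverings}

By Theorem \ref{main}, $\cR$ transforms the flow of $H_f$ into
\begin{equation}
q'(t)=q'(0),\qquad p'(t)=p'(0)+t\,\nabla f(q'(0)).
\label{flow}
\end{equation}
In particular all flows are complete. We now read off their qualitative behaviour.

\subsection{The trigonometric systems}

For $\mu=\ri$ the dual phase space has the coordinates $z_j'$, and $|z_j'|^2=\ip{\alpha_j^\vee}{q'}-g_j/m_j$ for $j\geq1$. The following is thus a restatement of Theorem \ref{main} and (\ref{flow}).

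\begin{corollary}\label{toric}
Let $\mu=\ri$ and $\rho_g:=\sum_{j=1}^r(g_j/m_j)\,\omega_j$. In the global coordinates $z'$ provided by $\cR$, which are homogeneous coordinates if $\beta=\ri$,
\begin{equation}
H_f=f(q'),\qquad q'=\rho_g+\sum_{j=1}^r|z_j'|^2\omega_j,\qquad
z_j'(t)=z_j'(0)\,e^{\ri t\ip{\omega_j}{\nabla f(q')}}\quad(1\leq j\leq r),
\end{equation}
with $z_0'$ constant if $\beta=\ri$. The actions $q'$ fill the polyhedron $\Delta'$. The joint level set over an interior point of a $k$-dimensional face is a single $k$-dimensional torus.
\end{corollary}

For example, the trigonometric Sutherland Hamiltonian of any root system becomes the function $\frac12|\rho_g+\sum_j|z_j'|^2\omega_j|^2$ on $\bC^r$. Its minimum is $\frac12|\rho_g|^2$, and the frequencies of small oscillations are $\ip{\omega_j}{\rho_g}$. The agreement of such data with the quantum spectrum was observed by Corrigan and Sasaki \cite{CS}.

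In the compact case the phase space carries two toric moment maps, the positions and the actions, and $\cR$ exchanges their roles. For $E_8$ this phase space is the weighted projective space with weights $(1,2,2,3,3,4,4,5,6)$. The quantum counterparts of the compact systems were studied by van Diejen and Emsiz \cite{vDE}.

\subsection{Factorized scattering}

Let $\mu,\beta\in\{0,1\}$, so that $\fC'=\fC$ is the Weyl chamber. For $\xi\in\fC$ define
\begin{equation}
S(\xi):=\frac12\sum_{\alpha>0}\alpha^\vee\log\Bigl(1+\mu^2\frac{\sh_{\ri\mu\beta}(g_\alpha)^2}{\sh_\beta(\ip{\alpha'}{\xi})^2}\Bigr).
\end{equation}

\begin{corollary}\label{scatt}
Let $f\in\cS'$ be strictly convex, let $(q(t),p(t))$ be any trajectory of $H_f$, and put $(\xi,\eta):=\cR(q(0),p(0))$. As $t\to\pm\infty$ we have $p(t)\to p^\pm$ and $q(t)-t\nabla f(p^\pm)\to q^\pm$, where
\begin{equation}
(q^+,p^+)=(\eta+S(\xi),\ \xi),\qquad (q^-,p^-)=(w_0(\eta-S(\xi)),\ w_0\xi).
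\end{equation}
Thus the wave maps are diffeomorphisms from $M$ onto $V\times(\pm\fC)$. The scattering map is $p^+=w_0p^-$, $q^+=w_0q^-+2S(p^+)$, and the shift is a sum of rank one shifts, one for each positive root.
\end{corollary}

\begin{proof}
Strict convexity and $W$-invariance give $v:=\nabla f(\xi)\in\fC$. Put $\eta_t:=\eta+tv$. Let $w:=1$ for $t\to+\infty$ and $w:=w_0$ for $t\to-\infty$.

Let $\mu=1$. By (\ref{duality}), $\sum_{\nu\in W\omega_j}e^{\ip{\nu}{q(t)}}=H'_{\omega_j}(\xi,\eta_t)$. In the expansion (\ref{tri}) of the right-hand side the term $\nu=w\omega_j$ dominates. Since $A'_{w\omega_j}(\xi)=e^{\pm\ip{w\omega_j}{S(\xi)}}$, we get
\[
\sum_{\nu\in W\omega_j}e^{\ip{\nu}{q(t)}}=e^{\ip{\omega_j}{w(\eta_t\pm S(\xi))}}(1+o(1)),\qquad j=1,\dots,r .
\]
The left-hand side lies between $e^{\ip{\omega_j}{q(t)}}$ and $|W|$ times this number. So $q(t)=twv+O(1)$, and $q(t)$ recedes from all walls. Then the term $\nu=\omega_j$ dominates on the left as well, and $q(t)=w(\eta_t\pm S(\xi))+o(1)$.

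Let $\mu=0$, and let $k\in\cS$ be homogeneous of degree $d$. By (\ref{Dunkl}), $H'_k$ is homogeneous of degree $d$ in $(p',\delta)$, and it is even in $\delta$. Hence $k(q(t))=k(\eta_t)+O(|t|^{d-2})$. The basic invariants are coordinates near $v$ and $-w_0v$, so after division by $|t|^d$ we find $q(t)=w\eta_t+O(1/|t|)$.

For the momenta we use the conserved function $K$ of (\ref{K0}) or (\ref{K1}). It keeps $p(t)$ bounded, and up to a constant it is $H_k$ for a strictly convex $k\in\cS'$. Apply the time one flow of $K$ to $(q(t),p(t))$. By (\ref{flow}) and the asymptotics just proved, the displacement of $q$ tends to $w\nabla k(\xi)=\nabla k(w\xi)$. Far from the walls, $\partial K/\partial q$ and $\partial K/\partial p-\nabla k(p)$ tend to zero, uniformly for bounded $p$. So the same displacement equals $\nabla k(p(t))+o(1)$. As $\nabla k$ is injective, $p(t)\to w\xi$.
\end{proof}

This extends to all reduced root systems the factorization found in \cite{R88} for type $A$ and in \cite{P2,P3} for systems of type $BC$.

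\subsection{Coverings}

Let $\mu=\ri$ and $\beta\neq\ri$. Let $P^\vee$ be the coweight lattice of $R$. The group $\Gamma:=2\pi P^\vee/2\pi Q^\vee$ is the centre of the simply connected compact group with root system $R$. An element $\zeta\in\Gamma$ acts on $M$ by $(q,p)\mapsto(\tilde q,wp)$, where $\tilde q\in\fC$ and $w\in W$ are determined by $\tilde q\equiv w(q+\zeta)$ modulo $2\pi Q^\vee$.

\begin{corollary}
The map $\cR$ transforms this action into the linear action $z_j'\mapsto e^{\ri\ip{\omega_j}{\zeta}}z_j'$ on $\bC^r$. Hence it descends to the quotients by any subgroup of $\Gamma$.
\end{corollary}

\begin{proof}
The action on $M$ fixes every $H_f$, since $H_f$ is $W$-invariant and depends on $q$ only through the $e^{\ri\ip{\alpha}{q}}$. It multiplies $\sum_{\nu\in W\lambda}e^{\ri\ip{\nu}{q}}$ by $e^{\ri\ip{\lambda}{\zeta}}$. The linear action fixes $q'$ and multiplies $u'_\nu$ by $e^{\ri\ip{\nu}{\zeta}}$. By (\ref{tri}) it multiplies $H'_\lambda$ by $e^{\ri\ip{\lambda}{\zeta}}$. Both actions are symplectic. So they correspond to each other on all of $\cA$, which separates points.
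\end{proof}

For $A_{n-1}$ and $\beta=0$ this is, up to sign conventions, the $\bZ_n$-action behind the diagram of coverings in \cite{R95,FA}.

\section{Discussion}

We have shown that the real dualities of \cite{R88,R95} exist for every reduced root system. The algebraic input is Cherednik's duality. What we added is Proposition \ref{component}, which characterizes a real phase space in terms that treat positions and Hamiltonians alike. The lattices play no part when $\mu=\beta=0$, and Theorem \ref{DAHA} then holds for every finite Coxeter group \cite{EG}. So the same proof gives the self-duality of the rational Calogero systems of types $H_3$, $H_4$ and $I_2(m)$.

Some real forms are outside the scope of Theorem \ref{main}. For the compact systems we assumed $h_g<2\pi$. In type $A$, larger couplings lead to further compact systems, in some of which the positions reach the walls of the alcove \cite{FKl,FD}. Their analogues for other root systems would require a study of $\cA$ along $D=0$. We have not considered systems with two species of particles. Nor do we obtain a reduction of Kazhdan--Kostant--Sternberg type for general $R$, and we do not know whether a finite-dimensional one exists for the exceptional systems.

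\appendix
\section{The hyperbolic system of type $A$ by reduction}

Let $\mathsf P_n$ be the space of positive definite Hermitian $n\times n$ matrices. Feh\'er and Ayadi \cite[Section 5]{FA} asked for a $U(n)$-symmetric free system on $\mathsf P_n\times\mathsf P_n$ that reduces to the hyperbolic Ruijsenaars--Schneider system. We give one here. As in the compact case \cite{FK3}, the unreduced bracket obeys the Jacobi identity on invariant functions, but it is not claimed to do so on all functions. The ingredients are the fusion bivector of \cite{AKM} and Ruijsenaars' commutation relation \cite{R88}. For the complex system see \cite{FR}.

For a real function $f(A,B)$ on $\mathsf P_n\times\mathsf P_n$, define Hermitian matrices $f_A,f_B$ by $df=\tr(f_A\,dA+f_B\,dB)$. With $(X,Y):=\re\tr(XY)$, set
\begin{equation}
\{f,h\}:=(Ah_A,Bf_B)-(Af_A,Bh_B).
\label{qP}
\end{equation}
The group $U(n)$ acts by simultaneous conjugation. The equations of motion of $h$ are
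\begin{equation}
\dot A=-\tfrac12(XA+AX^\dagger),\qquad \dot B=\tfrac12(YB+BY^\dagger),\qquad X:=Bh_B,\quad Y:=Ah_A .
\label{eom}
\end{equation}
The spectral invariants of $A$ commute and generate the free flows $(A,e^{tY/2}Be^{tY/2})$. Similarly, those of $B$ generate $(e^{-tX/2}Ae^{-tX/2},B)$. For $0<g<2\pi$ put $L:=B^{-1}$ and
\begin{equation}
\mathcal N:=\bigl\{(A,B)\bigm|\operatorname{rank}\bigl(e^{\ri g/2}AL-e^{-\ri g/2}LA\bigr)=1\bigr\}.
\end{equation}

\begin{theorem}
The bracket (\ref{qP}) is a Poisson bracket on the $U(n)$-invariant functions, and it descends to $\mathcal N/U(n)$. This quotient has global Darboux coordinates $q_1>\dots>q_n$, $p\in\bR^n$, in which the $e^{q_j}$ are the eigenvalues of $A$ and
\begin{equation}
\tr L^{\pm1}=\sum_{j=1}^ne^{\pm p_j}V_j,\qquad V_j:=\prod_{k\neq j}F_{jk}^{1/2},\qquad
F_{jk}:=1+\frac{\sin^2(g/2)}{\sinh^2\frac{q_j-q_k}{2}} .
\label{RSA}
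\end{equation}
The map $(A,B)\mapsto(\bar B^{-1},\bar A^{-1})$ induces an anti-symplectic involution of $\mathcal N/U(n)$ that exchanges the eigenvalues of $A$ and $L$.
\end{theorem}

\begin{proof}
The real Lie algebra $gl(n,\bC)$ acts on each factor by $A\mapsto XA+AX^\dagger$. The derivatives of $f$ along the two actions are $2(Af_A,X)$ and $2(Bf_B,X)$. So (\ref{qP}) is a multiple of the fusion bivector of these commuting actions. Put $Z_f:=Af_A+Bf_B$. By the fusion identity \cite[Section 5]{AKM}, which uses only the invariance of $(\ ,\ )$, the Jacobiator of $f,h,k$ is a constant multiple of
\[
(Z_f,[Z_h,Z_k])-(Af_A,[Ah_A,Ak_A])-(Bf_B,[Bh_B,Bk_B]).
\]
The form $(\cdot,[\cdot,\cdot])$ vanishes on Hermitian matrices. Conjugation by $A^{1/2}$ and by $B^{1/2}$ therefore shows that the last two terms vanish. For invariant functions the $Z$'s are Hermitian, so the first term vanishes too.

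For invariant $h$, equations (\ref{eom}) give $\frac{d}{dt}(AL)=-\frac12(Z_hAL+ALZ_h)$. Hence $AL$ and its adjoint $LA$ evolve by the same congruence, and the flow preserves $\mathcal N$. On $\mathcal N$, the bracket of invariant functions thus depends only on their restrictions.

Take $(A,B)\in\mathcal N$ with $A=\operatorname{diag}(e^{q_j})$. The matrix defining $\mathcal N$ is anti-Hermitian, with trace $2\ri\sin(g/2)\tr(AL)$ and $\tr(AL)>0$. So it equals $2\ri\sin(g/2)A^{1/2}vv^\dagger A^{1/2}$ for some $v\in\bC^n$. Equivalently,
\[
L_{jk}=\frac{v_j\bar v_k\sinh(\ri g/2)}{\sinh\frac12(q_j-q_k+\ri g)} .
\]
By Cauchy's formula, the principal minor of this matrix on an index set $J$ is the product of the $|v_j|^2$, $j\in J$, and of the $F_{jk}^{-1}$, $j<k$ in $J$. Hence it is positive definite exactly when all $v_j\neq0$ and the $q_j$ are distinct. Every orbit in $\mathcal N$ thus has a unique representative with $q_1>\dots>q_n$ and $v_j>0$. Defining $p_j$ by $L_{jj}=v_j^2=e^{p_j}V_j$, we obtain (\ref{RSA}).

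The functions $q_j,p_j$ extend to invariant functions near $\mathcal N$, by means of the eigenvalues of $A$ and the diagonal entries of $L$ in an orthonormal eigenbasis of $A$. The flow (\ref{eom}) of $q_j$ gives $\{q_j,q_k\}=0$ and $\{q_j,p_k\}=\delta_{jk}$. By the Jacobi identity, $\{p_j,p_k\}$ depends only on $q$ on $\mathcal N/U(n)$. Now $\tr L$ and $\tr L^{-1}$ commute under (\ref{qP}), since they depend only on $B$. They also commute under the canonical bracket \cite{RS}. Subtracting the two identities gives
\[
\sum_{j\neq k}e^{p_j-p_k}V_jV_k\{p_j,p_k\}=0 .
\]
The exponentials are linearly independent, so $\{p_j,p_k\}=0$.

The stated involution replaces $AL$ by its transpose, so it preserves $\mathcal N$. It interchanges the two actions of $gl(n,\bC)$ up to the automorphism $X\mapsto-X^T$, which preserves $(\ ,\ )$. Hence it reverses the sign of (\ref{qP}).
\end{proof}

\end{document}
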